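\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\wt}{\mathrm{wt}}

\begin{document}

\title{Counting without Correlation Decay at the Shearer Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic FPTAS for the partition function of every anti-ferromagnetic two-state spin system on the largest disk of normalized external fields that is zero-free for all graphs of maximum degree $\Delta$, \emph{including the boundary circle}. The exponent of the running time is an absolute constant, and $\Delta$ may grow with the graph. The boundary contains a phase transition at which the tree recursion does not contract and correlations decay only polynomially. For the hardcore model this is the Shearer threshold $-(\Delta-1)^{\Delta-1}/\Delta^{\Delta}$. With known hardness results, this classifies the approximability of the hardcore model at every negative fugacity.

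We also show that a bounded memory of the self-avoiding walk suffices throughout the Shearer region of any graph. On bounded-degree graphs this gives an FPTAS whose exponent does not depend on the distance to the boundary of that region. The existence of an FPTAS at the positive uniqueness threshold remains open.
\end{abstract}

\section{Introduction}

A two-state spin system on a graph $G=(V,E)$ has edge parameters $\beta\ge0$ and $\gamma>0$, and an external field $\lambda_v$ at each vertex. A configuration is the set $I\subseteq V$ of vertices in the first state. Its weight is $\beta^{e(I)}\gamma^{e(V\setminus I)}\prod_{v\in I}\lambda_v$, where $e(S)$ counts the edges inside $S$. The partition function is the sum of these weights. The system is anti-ferromagnetic if $\beta\gamma<1$, and the hardcore model is the case $\beta=0$, $\gamma=1$.

For positive fields, Li, Lu and Yin~\cite{LLY} extended the algorithms of~\cite{Weitz,SST} to all anti-ferromagnetic systems strictly inside the uniqueness region. Strictly outside it, approximation is hard~\cite{SS,GSV}. This classification omits the phase transition boundary. Its algorithms truncate a recursion on the tree of self-avoiding walks, so they need the recursion to contract. The exponent of their running time diverges as the contraction rate tends to $1$.

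On the real line the hardcore model has two such boundaries. One is the uniqueness threshold $\lambda_c(\Delta)=(\Delta-1)^{\Delta-1}/(\Delta-2)^\Delta$. The other is the Shearer threshold $-(\Delta-1)^{\Delta-1}/\Delta^\Delta$, which governs the Lov\'asz local lemma and the convergence of the cluster expansion~\cite{Shearer,ScottSokal}. At both, the derivative of the tree recursion at its fixed point has absolute value $1$.

The natural goal is a deterministic FPTAS at both thresholds. This paper reaches the second, for all anti-ferromagnetic systems. It falls short of the first, and it adds nothing to the known tractable range of positive fields.

\subsection{Our results}

Put $b=\beta\gamma\in[0,1)$ and $z_v=\lambda_v\gamma^{-\deg v}$. The partition function equals $\gamma^{|E|}Z(z)$, where
\[
Z(z)=\sum_{I\subseteq V}b^{e(I)}\prod_{v\in I}z_v ,\qquad 0^0=1 .
\]
We call the $z_v$ the \emph{normalized fields} and allow them to be complex. All numerical inputs have rational real and imaginary parts. An \emph{$\epsilon$-approximation} of $Z\neq0$ is a number $\widehat Z$ with $|\widehat Z/Z-1|\le\epsilon$. Throughout, $n=|V|$, $0<\epsilon\le1$, and $\Delta\ge2$ bounds the maximum degree. Define
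\[
g(x)=\frac{1-bx}{1-x},\qquad
\lambda^*(b,\Delta)=\max_{0\le x<1}\frac{x}{g(x)^{\Delta-1}} .
\]
In particular $\lambda^*(0,\Delta)=(\Delta-1)^{\Delta-1}/\Delta^\Delta$. The number $\lambda^*(b,\Delta)$ is the radius of the largest disk on which $Z$ has no zeros for all graphs of maximum degree $\Delta$~\cite{Shearer,ScottSokal}.

\begin{theorem}\label{thm-disk}
There is a deterministic algorithm which, given $G$, $b\in[0,1)$, $\epsilon$, and fields with $|z_v|\le\lambda^*(b,\Delta)$ for all $v$, computes an $\epsilon$-approximation of $Z(z)$. Its running time is polynomial in the input length, $1/\epsilon$ and $1/(1-b)$, with an absolute exponent. The same holds if $|z_v|\le\bigl(1+\frac{1-b}{72n^2}\bigr)\lambda^*(b,\Delta)$.
\end{theorem}

The following result is its hardness counterpart.

\begin{theorem}[Due to \cite{BGGS}]\label{thm-hard}
Let $\Delta\ge3$ and let $\lambda<-\lambda^*(0,\Delta)$ be rational. For the hardcore model with fugacity $\lambda$ on graphs of maximum degree at most $\Delta$, approximating $|Z|$ within a factor $1.01$ is \#P-hard.
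\end{theorem}

A particular graph may have a larger zero-free region. The \emph{Shearer region} of $(G,b)$ consists of the vectors $p\ge0$ such that $Z(-p')>0$ whenever $0\le p'\le p$.

\begin{theorem}\label{thm-shearer}
Let $0<\delta\le1$, and let $p$ be a positive vector such that $(1+\delta)p$ lies in the Shearer region of $(G,b)$. Put $p_{\min}=\min_vp_v$. Given $p$, $\delta$ and fields with $|z_v|\le p_v$, an $\epsilon$-approximation of $Z(z)$ can be computed deterministically in time
\[
\Delta^{O(\delta^{-1}\log(1/p_{\min}))}
\]
times a polynomial in the input length, $1/\delta$ and $1/\epsilon$. The polynomial has an absolute exponent.
\end{theorem}

\subsubsection{Compression and memory}

We evaluate the recursion to its full depth $n$. Each message is a function of the walk leading to it. We store that function as an average of polynomially many monomials and shorten the average after every arithmetic operation. This representation and the shortening procedure are due to Yin and Zhang~\cite{YZ}, who use them under a high-temperature condition.

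Two further steps lead to our theorems. First, the procedure needs no contraction. The total error is controlled by one quantity, the weighted size of the derivations of a circuit, and this quantity stays polynomial at a critical point.

Second, the procedure needs a dominating recursion with few states. We use one that remembers only the last $M$ steps of the walk. If $q$ lies in the Shearer region, then this recursion converges at the fields $q_v^{1+1/M}$. The proof takes a geometric mean of exact messages over all memory lengths up to $M$.

\subsubsection{Implications of the main results}

\paragraph{In terms of external field.}
Fix $\Delta\ge3$ and a rational fugacity $\lambda<0$ for the hardcore model. There is an FPTAS if $\lambda\ge-\lambda^*(0,\Delta)$, and approximation is \#P-hard otherwise. Combined with~\cite{Weitz,SS,GSV}, this leaves $\lambda_c(\Delta)$ as the only rational fugacity at which neither an FPTAS nor hardness is established.

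\paragraph{In terms of slack.}
Fix $b$ and consider a uniform field $\lambda$ such that $(1+\delta)|\lambda|$ is in the Shearer region of the input graph. If $|\lambda|\le\lambda^*(b,\Delta)$, Theorem~\ref{thm-disk} applies. Otherwise $|\lambda|>\lambda^*(0,\Delta)\ge 1/(e\Delta)$, and Theorem~\ref{thm-shearer} gives running time $\exp(O(\delta^{-1}\log^2\Delta))\cdot(n/\epsilon)^{O(1)}$. The slack no longer appears in the exponent of $n$.

\subsection{Related works}

Shearer~\cite{Shearer} identified the region that bears his name as the exact range of the local lemma. Scott and Sokal~\cite{ScottSokal} related it to zero-free polydiscs and extended it to soft repulsive interactions.

Inside that region, Patel and Regts~\cite{PR} gave an FPTAS for the hardcore model on bounded-degree graphs through Barvinok's interpolation method~\cite{Barvinok}. Independently, Harvey, Srivastava and Vondr\'ak~\cite{HSV} used correlation decay to obtain running time $(n/(\epsilon\delta))^{O(\log\Delta/\sqrt\delta)}$ at slack $\delta$. Neither bound is polynomial at the threshold. Hardness beyond the threshold was proved in~\cite{GGS} and strengthened in~\cite{BGGS}.

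The closest work is that of Yin and Zhang~\cite{YZ}. For the hardcore model with $0\le\lambda\le(1-\delta)\lambda_c(\Delta)$ they obtain time $(n/\epsilon)^{O_\delta(1)}$ without a degree bound. They compress the recursion at small fields and then extrapolate analytically, and the exponent depends on $\delta$ through the extrapolation. Our Lemma~\ref{lem-compress} and the dynamic program for inner products are theirs, with minor changes. The lemma is a deterministic form of Maurey's sampling argument~\cite{Pisier}. We do not extrapolate.

Walks with finite memory are a standard way to bound connective constants, and they were used for spin systems in~\cite{SSSY}. At the positive threshold, rapid mixing and hence randomized approximation were established in~\cite{CCYZ,CJMYZ}.

\section{Definitions and preliminaries}\label{sec-def}

We write $\circ$ for the coordinatewise product. A \emph{state} is a vector $m\in[0,1]^V$. It describes the system with fields $m\circ z$, so setting $m_v=0$ deletes $v$. For $k\in\mathbb Z_{\ge0}^V$ let $m^k=\prod_vm_v^{k_v}$. We use repeatedly that
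\[
g(x)=1+(1-b)(x+x^2+\cdots)
\]
has nonnegative coefficients.

\subsection{The tree recursion}

Multiply all fields by a formal variable $t$. Let $Z^{v\in I}(m)$ and $Z^{v\notin I}(m)$ be the contributions to $Z(t\,m\circ z)$ of the sets that contain $v$ and that avoid $v$. Define the formal power series
\[
r_v(m)=-Z^{v\in I}(m)/Z^{v\notin I}(m).
\]
Fix a linear order on $V$. For adjacent $v,w$, let $a^{vw}$ be the state that equals $0$ at $v$, equals $b$ at the neighbors of $v$ preceding $w$, and equals $1$ elsewhere. The next lemma is Weitz's recursion~\cite{Weitz} in this notation.

\begin{lemma}\label{lem-rec}
$\displaystyle r_v(m)=-t\,m_vz_v\prod_{w\in N(v)}g\bigl(r_w(m\circ a^{vw})\bigr)$.
\end{lemma}
\begin{proof}
Let $w_1<\dots<w_d$ be the neighbors of $v$. Obtain $m^{(0)}$ from $m$ by setting coordinate $v$ to zero, and obtain $m^{(i)}$ from $m^{(i-1)}$ by multiplying coordinate $w_i$ by $b$. Write $Z_i=Z(t\,m^{(i)}\circ z)$. Then $Z^{v\notin I}(m)=Z_0$ and $Z^{v\in I}(m)=t\,m_vz_vZ_d$. Splitting on the spin of $w_i$ gives $Z_i/Z_{i-1}=g(r_{w_i}(m^{(i-1)}))$. Finally $m^{(i-1)}=m\circ a^{vw_i}$.
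\end{proof}

Enumerate $V$ as $v_1,\dots,v_n$, and let $\chi_i$ be the indicator vector of $\{v_i,\dots,v_n\}$. Deleting the vertices one at a time gives
\begin{equation}\label{eq-telescope}
Z(tz)=\prod_{i=1}^n\bigl(1-r_{v_i}(\chi_i)\bigr).
\end{equation}

\subsection{The admissibility condition}

Fix an integer $M\ge1$. A \emph{window} is a walk $h=(u_0,\dots,u_k)$ with $0\le k\le M$. There are at most $2n\Delta^M$ windows. Put
\[
a(h)=a^{u_0u_1}\circ\cdots\circ a^{u_{k-1}u_k},
\]
which is the all-ones vector if $k=0$.

Let $v=u_k$ and $w\in N(v)$. The window $hw$ is obtained by appending $w$ to $h$ and, if $k=M$, discarding the first step. Let $\bar a(h)=a^{u_0u_1}$ if $k=M$, and let $\bar a(h)$ be the all-ones vector otherwise. Then
\begin{equation}\label{eq-slide}
a(h)\circ a^{vw}=\bar a(h)\circ a(hw).
\end{equation}
Whenever a formula involves a window $h$, the letter $v$ denotes its last vertex.

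\begin{definition}\label{def-adm}
For $p\in\mathbb R_{\ge0}^V$, set $y_h^0=0$ and
\begin{equation}\label{eq-major}
y_h^\ell=p_v\,a(h)_v\prod_{w\in N(v)}g\bigl(y_{hw}^{\ell-1}\bigr).
\end{equation}
We call $p$ \emph{$M$-admissible} if $y_h^\ell<1$ for every window $h$ and every $\ell\le n$.
\end{definition}

Since $g$ is increasing on $[0,1)$, decreasing $p$ preserves admissibility. Both of our algorithmic theorems follow from the next one.

\begin{theorem}\label{thm-general}
Let $0<\delta\le1$ and suppose that the vector $((1+\delta)|z_v|)_{v\in V}$ is $M$-admissible. Then $Z(z)\neq0$. Given $M$ and $\delta$, an $\epsilon$-approximation of $Z(z)$ can be computed deterministically in time polynomial in the input length, $\Delta^M$, $1/\delta$ and $1/\epsilon$.
\end{theorem}

\section{Evaluating recursions without contraction}\label{sec-circuit}

This section treats a general class of recursions whose state is updated multiplicatively.

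\begin{definition}
A \emph{history circuit} is a finite directed acyclic multigraph with a root $o$ from which every gate is reachable. Each wire $e$ leads from a gate to a child $x_e$ and carries a state $a_e$. Each gate $x$ computes a function $F_x$ of the state and has one of three types.
\begin{itemize}
\item An \emph{input gate} has no wires. It computes $\omega$ or $\omega m_v$, for some $v\in V$ and some complex $\omega$ with $|\omega|\le1$.
\item A \emph{sum gate} has at least one wire, and its wires have weights $c_e>0$. It computes $\sum_ec_eF_{x_e}(m\circ a_e)$.
\item A \emph{product gate} has two wires $e,e'$. It computes $F_{x_e}(m\circ a_e)\,F_{x_{e'}}(m\circ a_{e'})$.
\end{itemize}
A \emph{derivation} is a tree obtained by unfolding the circuit from $o$, following one wire at each occurrence of a sum gate and both wires at each occurrence of a product gate. Its weight $\wt(T)$ is the product of the weights $c_e$ it uses, with multiplicity, and $|T|$ is its number of nodes. The \emph{weighted size} of the circuit is $\sum_T\wt(T)\,|T|$.
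\end{definition}

\begin{theorem}\label{thm-circuit}
Given a history circuit, a state $m^0$, an upper bound $\sigma\ge1$ on the weighted size, and $0<\eta\le1$, one can deterministically compute $F_o(m^0)$ within additive error $\eta$ in time polynomial in the input length and $\sigma/\eta$.
\end{theorem}

The proof uses the following procedure from~\cite{YZ}.

\begin{lemma}\label{lem-compress}
Let $\phi_1,\dots,\phi_P$ be complex functions of modulus at most $1$ on a probability space. Let $W=\sum_i\pi_i\phi_i$ be a convex combination, and let $N\ge1$. Given the weights $\pi_i$ and the inner products $\langle\phi_i,\phi_j\rangle$, one can find in time polynomial in $P$ and $N$ indices $i_1,\dots,i_N$ such that
\[
\Bigl\|\frac1N\sum_{j=1}^N\phi_{i_j}-W\Bigr\|_2\le\sqrt{2/N}.
\]
It suffices to know the data to an additive accuracy that is inverse polynomial in $P$ and $N$.
\end{lemma}
\begin{proof}
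Put $D_k=\sum_{j\le k}(\phi_{i_j}-W)$. Averaging over $i$ with weights $\pi_i$ cancels the cross term, so
\[
\sum_i\pi_i\|D_k+\phi_i-W\|_2^2=\|D_k\|_2^2+\sum_i\pi_i\|\phi_i-W\|_2^2\le\|D_k\|_2^2+1 .
\]
Each number $\|D_k+\phi_i-W\|_2^2$ is a quadratic form in the inner products, with coefficients of total absolute value at most $4N^2$. We can therefore estimate it within $1/2$. Choose $i_{k+1}$ to minimize the estimate. Then $\|D_{k+1}\|_2^2\le\|D_k\|_2^2+2$, and hence $\|D_N\|_2^2\le2N$.
\end{proof}

\subsection*{Proof of Theorem \ref{thm-circuit}.}

We describe the algorithm in exact arithmetic. Appendix~\ref{app-bits} treats the precision.

\paragraph{Normalization.}
Let $A_x>0$ be the value of gate $x$ when every input gate is replaced by the constant $1$, and put $U_x=F_x/A_x$. For a wire $e$ leaving a sum gate $x$, let $\pi_e=c_eA_{x_e}/A_x$. For a wire leaving a product gate, let $\pi_e=1$. In terms of the functions $U_x$, a sum gate takes a convex combination with weights $\pi_e$, and a product gate takes a product. By induction, $|U_x|\le1$ at every state.

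\paragraph{The history measures.}
A directed path $e_1,\dots,e_j$ from $o$ has mass $\pi_{e_1}\cdots\pi_{e_j}$ and final state $m^0\circ a_{e_1}\circ\cdots\circ a_{e_j}$. Let $\mu_x$ be the finite measure on states obtained by adding up all paths that end at $x$. Write $|\mu_x|>0$ for its total mass.

Draw a derivation by choosing independently, at each occurrence of a sum gate, the wire $e$ with probability $\pi_e$. This produces $T$ with probability $\wt(T)/A_o$. The expected number of occurrences of $x$ is $|\mu_x|$. Therefore
\begin{equation}\label{eq-mass}
A_o\sum_x|\mu_x|=\sum_T\wt(T)\,|T|\le\sigma .
\end{equation}

The support of $\mu_x$ may be exponentially large, but its moments are easy to compute. For any $k\in\mathbb Z_{\ge0}^V$ we have $\int m^k\,d\mu_o=(m^0)^k$, and for $x\ne o$,
\begin{equation}\label{eq-moment}
\int m^k\,d\mu_x=\sum_{e:\,x'\to x}\pi_e\,a_e^k\int m^k\,d\mu_{x'} .
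\end{equation}
One pass through the circuit thus gives a prescribed moment at every gate.

\paragraph{The algorithm.}
An \emph{atom} is a function $m\mapsto\omega m^k$ with $|\omega|\le1$. Atoms are closed under products and under substitutions $m\mapsto m\circ a$. The inner product of two atoms under $\mu_x/|\mu_x|$ is a constant times a moment, so \eqref{eq-moment} computes it.

Let $N=\lceil8\sigma^2/\eta^2\rceil$. Processing children before parents, we compute for each gate an average $\widehat U_x$ of $N$ atoms. An input gate is an atom already, and we set $\widehat U_x=W_x=U_x$. At a sum gate or a product gate, first form
\[
W_x(m)=\sum_e\pi_e\,\widehat U_{x_e}(m\circ a_e)
\qquad\text{or}\qquad
W_x(m)=\widehat U_{x_e}(m\circ a_e)\,\widehat U_{x_{e'}}(m\circ a_{e'}),
\]
respectively. In both cases $W_x$ is a convex combination of polynomially many atoms. Apply Lemma~\ref{lem-compress} to $W_x$ with the probability measure $\mu_x/|\mu_x|$, and call the result $\widehat U_x$. The output is $A_o\widehat U_o(m^0)$.

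\paragraph{The error.}
All the functions $U_x$ and $\widehat U_x$ have modulus at most $1$ everywhere. Hence the error of a product is at most the sum of the errors of its two factors. For every gate $x$ and every state $m$,
\[
|\widehat U_x-U_x|(m)\le|\widehat U_x-W_x|(m)+\sum_{e\text{ leaving }x}\pi_e\,|\widehat U_{x_e}-U_{x_e}|(m\circ a_e).
\]
Iterate this inequality from the root. The definition of $\mu_x$, the Cauchy--Schwarz inequality and Lemma~\ref{lem-compress} give
\[
|\widehat U_o-U_o|(m^0)\le\sum_x\int|\widehat U_x-W_x|\,d\mu_x\le\sqrt{2/N}\,\sum_x|\mu_x| .
\]
By \eqref{eq-mass}, the output differs from $F_o(m^0)$ by at most $\sigma\sqrt{2/N}\le\eta/2$. The remaining $\eta/2$ covers the numerical evaluation of the output.\qed

\section{Algorithmic implications}\label{sec-alg}

\subsection*{Proof of Theorem \ref{thm-general}.}

Choose rational numbers $p_v$ with $|z_v|\le p_v\le(1+\delta/3)|z_v|$. Since $(1+\delta/3)^2\le1+\delta$, the vector $(1+\delta/3)p$ is admissible. After renaming $\delta/3$ as $\delta$, we may assume that $|z_v|\le p_v$ and that $(1+\delta)p$ is $M$-admissible.

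\paragraph{Domination.}
Let $Y_h^\ell(t)$ be the formal power series defined by \eqref{eq-major} with $tp$ in place of $p$. Its coefficients are nonnegative and its constant term is zero. By induction on $\ell$, admissibility shows that it converges at $t=1+\delta$ and that
\begin{equation}\label{eq-Y}
Y_h^\ell(1+\delta)<1\qquad(\ell\le n).
\end{equation}

We now rewrite the exact recursion so that the state records only the steps that have left the window. Define formal series by $R_h^0(m)=0$ and
\begin{equation}\label{eq-R}
R_h^\ell(m)=-t\,z_v\,a(h)_v\,m_v\prod_{w\in N(v)}g\Bigl(R_{hw}^{\ell-1}\bigl(m\circ\bar a(h)\bigr)\Bigr).
\end{equation}
We claim that $R_h^\ell(m)=r_v(m\circ a(h))$ whenever $m\circ a(h)$ has at most $\ell$ nonzero coordinates. If its coordinate $v$ is zero, both sides vanish, and this covers $\ell=0$. Otherwise each state $m\circ a(h)\circ a^{vw}$ has at most $\ell-1$ nonzero coordinates. The claim then follows by induction from Lemma~\ref{lem-rec} and \eqref{eq-slide}.

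In particular $r_v(m)=R_{(v)}^n(m)$ for every $m$, where $(v)$ is the window with no steps. Comparing \eqref{eq-R} with \eqref{eq-major} shows that the coefficients of $R_h^\ell(m)$ are bounded in modulus by those of $Y_h^\ell$. So $r_v(m)$ converges absolutely at $t=1$, and there
\begin{equation}\label{eq-away}
|r_v(m)|\le Y_{(v)}^n(1)\le\frac{Y_{(v)}^n(1+\delta)}{1+\delta}<\frac1{1+\delta},
\qquad\text{so}\qquad |1-r_v(m)|\ge\frac\delta2 .
\end{equation}
Identity \eqref{eq-telescope} therefore holds numerically at $t=1$, and $Z(z)\ne0$.

\paragraph{Removing division.}
Put $\eta=\epsilon\delta/(4n)$ and take an integer $J\ge2\delta^{-1}\ln(4/\eta)$ of that order. Replace $g$ by the polynomial $1+(1-b)(x+\dots+x^J)$ in the definitions of $R_h^\ell$ and $Y_h^\ell$. Call the resulting polynomials $\widetilde R_h^\ell$ and $\widetilde Y_h^\ell$. Both are still dominated coefficientwise by $Y_h^\ell$.

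All the messages vanish at $t=0$, so $\widetilde R_h^\ell$ and $R_h^\ell$ agree up to degree $J$. By \eqref{eq-Y}, at $t=1$,
\begin{equation}\label{eq-trunc}
\bigl|\widetilde R_{(v)}^n(m)-r_v(m)\bigr|\le2(1+\delta)^{-J}\le\eta/2 .
\end{equation}

\paragraph{The circuit.}
For each pair $(\ell,h)$ we build a gate $\mathsf R_h^\ell$ computing $\widetilde R_h^\ell$ at $t=1$, and a gate $\mathsf G_h^\ell$ computing the truncated $g$ of it. If $\ell=0$ or $p_va(h)_v=0$, then $\widetilde R_h^\ell=0$. In that case we omit $\mathsf R_h^\ell$ and let $\mathsf G_h^\ell$ be the constant $1$. Otherwise, let $w_1,\dots,w_d$ be the neighbors of $v$ and set
\begin{gather*}
\mathsf R_h^\ell=p_va(h)_v\cdot\mathsf P_0,\qquad
\mathsf P_0=\Bigl(-\frac{z_v}{p_v}\,m_v\Bigr)\times\mathsf P_1,\qquad
\mathsf P_i=\mathsf G_{hw_i}^{\ell-1}\times\mathsf P_{i+1}\ \ (1\le i\le d),\qquad
\mathsf P_{d+1}=1,\\
\mathsf S_1=1,\qquad
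\mathsf Q_j=\mathsf R_h^\ell\times\mathsf S_j,\qquad
\mathsf S_{j+1}=1+\mathsf Q_j,\qquad
\mathsf G_h^\ell=1+(1-b)\,\mathsf Q_J .
\end{gather*}
Here $\mathsf R_h^\ell$ is a sum gate with a single wire, and the gates $\mathsf P_i,\mathsf S_j,\mathsf Q_j$ belong to the pair $(\ell,h)$. The wire from $\mathsf P_i$ to $\mathsf G_{hw_i}^{\ell-1}$ carries the state $\bar a(h)$. All other wires carry the all-ones state.

Root the circuit at $\mathsf R_{(v)}^n$ and keep the reachable gates. There are $O(n^2\Delta^M(\Delta+J))$ of them. If the root is omitted, then $r_v=0$ and there is nothing to compute.

To bound the weighted size, charge the following nodes of a derivation to each occurrence of an $\mathsf R$-gate:
\begin{itemize}
\item the gate itself, the gates $\mathsf P_0,\dots,\mathsf P_{d+1}$ below it, and the input gate $-(z_v/p_v)m_v$;
\item the $d$ $\mathsf G$-gates below these, and their constant children, if chosen;
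\item the $\mathsf Q$-gate directly above it, the $\mathsf S$-gate beside it, and the constant child of that $\mathsf S$-gate, if chosen.
\end{itemize}
Every node is charged, and each occurrence receives at most $3\Delta+7\le7\Delta$ nodes. The derivations with exactly $j$ occurrences of $\mathsf R$-gates have total weight $[t^j]\widetilde Y_{(v)}^n$. Since $j\le(1+\delta)^j/\delta$, the weighted size is at most
\[
7\Delta\sum_jj\,[t^j]Y_{(v)}^n\le\frac{7\Delta}\delta\,Y_{(v)}^n(1+\delta)\le\frac{7\Delta}{\delta}.
\]

\paragraph{Conclusion.}
Apply Theorem~\ref{thm-circuit} with $\sigma=7\Delta/\delta$ and accuracy $\eta/2$. Together with \eqref{eq-trunc}, this gives each $r_{v_i}(\chi_i)$ within additive error $\eta$. By \eqref{eq-away}, each factor of \eqref{eq-telescope} then has relative error at most $2\eta/\delta=\epsilon/(2n)$. Their product has relative error at most $e^{\epsilon/2}-1\le\epsilon$. The running time is polynomial in the stated parameters.\qed

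\paragraph{The closed disk.}
At the threshold, a recursion of depth $n$ retains a slack of order $n^{-2}$. The following lemma is proved in Appendix~\ref{app-threshold}.

\begin{lemma}\label{lem-boundary}
The constant vector with entries $\bigl(1+\frac{\sqrt{1-b}}{24n^2}\bigr)\lambda^*(b,\Delta)$ is $2$-admissible.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm-disk}]
Since $\lambda^*(b,\Delta)$ decreases in $\Delta$, we may assume $\Delta\le\max\{2,n\}$. Let $\delta=(1-b)/(72n^2)$. If $|z_v|\le(1+\delta)\lambda^*$, then
\[
(1+\delta)|z_v|\le(1+3\delta)\lambda^*\le\Bigl(1+\frac{\sqrt{1-b}}{24n^2}\Bigr)\lambda^* .
\]
Apply Lemma~\ref{lem-boundary} and Theorem~\ref{thm-general} with $M=2$.
\end{proof}

\paragraph{The Shearer region.}
Forgetting old steps restores deleted vertices, which may increase a message by a large factor. Averaging over the memory length spreads this loss over $M$ levels.

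\begin{lemma}\label{lem-memory}
If a positive vector $q$ lies in the Shearer region of $(G,b)$, then the vector $(q_v^{1+1/M})_{v\in V}$ is $M$-admissible for every $M\ge1$.
\end{lemma}
\begin{proof}
Let $\rho_v(m)$ be the value of $-Z^{v\in I}(m)/Z^{v\notin I}(m)$ at $t=1$ and $z=-q$. All the partition functions in the proof of Lemma~\ref{lem-rec} are now positive, so that proof applies to these numbers. The quantity $1-\rho_v(m)$ is also a ratio of two positive partition functions. Hence $0\le\rho_v(m)<1$ and
\[
\rho_v(m)=q_vm_v\,\Pi_v(m),\qquad
\Pi_v(m):=\prod_{w\in N(v)}g\bigl(\rho_w(m\circ a^{vw})\bigr)\ge1 .
\]

Let $h$ be a window with $k$ steps, and let $0\le j\le M$. Write $h[j]$ for the walk formed by the last $\min\{j,k\}$ steps of $h$. Put
\[
\rho_h^j=\rho_v\bigl(a(h[j])\bigr),\qquad \Pi_h^j=\Pi_v\bigl(a(h[j])\bigr).
\]
For $j\le M-1$ we have $a(h[j])\circ a^{vw}=a((hw)[j+1])$. Therefore $\Pi_h^j=\prod_wg(\rho_{hw}^{j+1})$. Define
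\[
x_h=\Bigl(\prod_{j=1}^M\rho_h^j\Bigr)^{1/M}\in[0,1).
\]
Since $g$ has nonnegative coefficients, H\"older's inequality gives $g(x_{hw})\le\prod_{j=1}^Mg(\rho_{hw}^j)^{1/M}$. Multiplying over $w$, we get
\[
\prod_{w\in N(v)}g(x_{hw})\le\Bigl(\prod_{j=0}^{M-1}\Pi_h^j\Bigr)^{1/M}.
\]

On the other hand, $a(h[j])_v\ge a(h)_v$ and $\Pi_h^M\ge1$. The state $a(h[0])$ is all ones, so $q_v\Pi_h^0=\rho_h^0<1$. These three facts give
\[
x_h\ \ge\ q_v\,a(h)_v\Bigl(\prod_{j=1}^{M}\Pi_h^j\Bigr)^{1/M}
\ \ge\ q_v^{1+1/M}a(h)_v\Bigl(\prod_{j=0}^{M-1}\Pi_h^j\Bigr)^{1/M}
\ \ge\ q_v^{1+1/M}a(h)_v\prod_{w\in N(v)}g(x_{hw}).
\]
Thus $x$ is a supersolution of \eqref{eq-major} for the fields $q_v^{1+1/M}$. Induction on $\ell$ gives $y_h^\ell\le x_h<1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-shearer}]
Put $q=(1+\delta)p$ and $M=\lceil4\delta^{-1}\ln(1/p_{\min})\rceil$. Every $q_v$ is less than $1$, so $\ln(1/p_{\min})\ge\delta/2$ and $M=O(\delta^{-1}\log(1/p_{\min}))$. We have $q_v^{1/M}\ge e^{-\delta/4}$. Also $\ln\frac{1+\delta}{1+\delta/2}\ge\frac{\delta/2}{1+\delta}\ge\frac\delta4$. Hence
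\[
q_v^{1+1/M}\ge(1+\delta)e^{-\delta/4}p_v\ge(1+\delta/2)|z_v| .
\]
Apply Lemma~\ref{lem-memory} and Theorem~\ref{thm-general} with slack $\delta/2$.
\end{proof}

\section{The two thresholds}\label{sec-limits}

We first record that Theorem~\ref{thm-disk} holds where exponential correlation decay fails. This slow convergence is known; see the discussion of the slack in~\cite{HSV}.

Take the field $-\lambda^*(b,\Delta)$ on the complete $(\Delta-1)$-ary tree with $\ell$ levels. Its root ratio $\xi_\ell$ satisfies $\xi_0=0$ and $\xi_{\ell+1}=f(\xi_\ell)$, where $f$, $x^*$ and $K$ are defined in Appendix~\ref{app-threshold}. Since $f$ is increasing, strictly convex and tangent to the diagonal at $x^*$, the sequence increases to $x^*$. Inequality \eqref{eq-taylor} and induction give
\[
x^*-\xi_\ell\ \ge\ \frac{x^*}{K(\ell+1)} .
\]
Truncation with error $\eta$ therefore requires depth $\Omega(1/\eta)$.

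The method does not reach the positive threshold. Admissibility depends only on the moduli $|z_v|$, and it implies that $Z$ has no zeros on the corresponding polydisc. So for all graphs of maximum degree $\Delta$ it cannot hold beyond the radius $\lambda^*$, which for the hardcore model is smaller than $\lambda_c$. At $-\lambda^*$ all terms of the expanded recursion have the same sign, and taking absolute values loses nothing. At $\lambda_c$ convergence depends on cancellation, which the weighted size of a circuit does not register. Whether there is an FPTAS at $\lambda_c$ remains open.

\appendix

\section{The Shearer threshold}\label{app-threshold}

We prove Lemma~\ref{lem-boundary}. Put $d=\Delta-1$, $s=\sqrt{1-b}$, $K=3/s$ and $f(x)=\lambda^*g(x)^d$.

\paragraph{The critical point.}
The function $x/g(x)^d$ tends to $0$ at both ends of $[0,1)$, so it has an interior maximizer $x^*$. There $f(x^*)=x^*$ and $f'(x^*)=1$. Write
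\[
L(x)=\frac{g'(x)}{g(x)}=\frac{1-b}{(1-x)(1-bx)} .
\]
Then $d\,x^*L(x^*)=1$.

At $\bar x=1/(1+s)$ we have $1-\bar x=s/(1+s)$ and $1-b\bar x=s$. Hence $\bar xL(\bar x)=1$ and $\bar xg(\bar x)=1$. Since $xL(x)$ is increasing, $x^*\le\bar x$. Consequently
\begin{equation}\label{eq-root}
x^*g(x^*)\le1,\qquad \frac{x^*}{1-x^*}\le\frac1s .
\end{equation}

Next, $f''=f\cdot(d^2L^2+dL')$ and $L'/L=\frac1{1-x}+\frac b{1-bx}\le\frac2{1-x}$. Therefore
\[
x^*f''(x^*)=1+x^*\frac{L'(x^*)}{L(x^*)}\le1+\frac2s\le K .
\]
The function $f''$ is increasing because $f$ has nonnegative coefficients. Taylor's theorem gives
\begin{equation}\label{eq-taylor}
f\bigl(x^*(1-u)\bigr)\le x^*\bigl(1-u+Ku^2/2\bigr)\qquad(0\le u\le1).
\end{equation}

\paragraph{A supersolution.}
Let $\theta=1/(8Kn^2)=s/(24n^2)$. For $0\le\ell\le n$ define
\[
u_\ell=\frac{2n-\ell}{4Kn^2},\qquad x_\ell=x^*(1-u_\ell).
\]
Then $0<u_\ell\le1/(2Kn)$, so $Ku_\ell^2/2\le\theta$ and $1-u_\ell+Ku_\ell^2/2\le1$. Also $u_{\ell+1}=u_\ell-2\theta$. By \eqref{eq-taylor},
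\begin{equation}\label{eq-super}
(1+\theta)f(x_\ell)\le x^*(1-u_\ell+2\theta)=x_{\ell+1}\qquad(\ell<n).
\end{equation}

Run \eqref{eq-major} with $M=2$ and $p_v=(1+\theta)\lambda^*$. Suppose a window $h$ has at least one step, and let $(u,v)$ be its last step. Then $hu=(u,v,u)$ and $a(hu)_u=0$, so $y_{hu}^{\ell}=0$ for all $\ell$. Thus at most $d$ factors in \eqref{eq-major} differ from $1$, and each comes from a window with at least one step. Induction using \eqref{eq-super} gives $y_h^\ell\le x_\ell<1$ for all such windows.

A window with no steps has at most one more factor. For it and $\ell\ge1$, \eqref{eq-super} and \eqref{eq-root} give
\[
y_h^\ell\le(1+\theta)f(x_{\ell-1})\,g(x_{\ell-1})\le x_\ell\,g(x_{\ell-1})<x^*g(x^*)\le1 .
\]
This proves the lemma.\qed

\section{Bit complexity}\label{app-bits}

We check that the algorithm of Section~\ref{sec-circuit} runs in polynomial time on a Turing machine. Let $D$ be the number of gates.

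\paragraph{Positive quantities.}
The numbers $A_x$, $\pi_e$ and $|\mu_x|$, and the ratios $\pi_e|\mu_{x'}|/|\mu_x|$, are obtained from positive rationals by $T$ additions, multiplications and divisions. Here $T$ is polynomial in the input length. Use floating-point numbers with $B$-bit mantissas and binary exponents. There are no subtractions, so the relative errors are at most $2^{O(T)-B}$, and the exponents have polynomially many bits. A polynomial $B$ therefore gives every accuracy required below.

\paragraph{Atoms.}
Every atom the algorithm produces is the monomial of a derivation from some gate. Such a derivation has at most $2^D$ leaves. The atom is a product of powers of the coordinates $m_v$, the input labels and the coordinates of the states $a_e$, each with exponent at most $2^D$. We store these exponents exactly, in binary. Products and substitutions of atoms are then exact operations. All the bases have modulus at most $1$, so repeated squaring evaluates the constant of an atom, or a power $a_e^k$, to $B$ bits in polynomial time.

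\paragraph{Inner products and output.}
After division by $|\mu_x|$, equation \eqref{eq-moment} expresses each normalized moment as a convex combination of earlier normalized moments, multiplied by numbers in $[0,1]$. Absolute errors thus grow by at most a polynomial factor over the whole circuit. This supplies the accuracy needed in Lemma~\ref{lem-compress}. That lemma uses numerical values only to choose indices, and its guarantee concerns the exact atoms chosen. Finally $A_o\le\sigma$, so the output $A_o\widehat U_o(m^0)$ can be evaluated within $\eta/2$ in polynomial time.

\end{document}
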